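\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}

\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\free}{free}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Vis}{Vis}

\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\RF}{\mbox{\sc Random-Facet}}
\newcommand{\RE}{\mbox{\sc Random-Edge}}
\newcommand{\GD}{\mbox{\sc Greatest-Decrease}}

\title[A Lower Bound for All Deterministic Orientation-Based Rules]
{A Lower Bound for All Deterministic Orientation-Based Pivot Rules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every deterministic pivot rule that is guided by the edge
orientations at the vertices it visits needs at least
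$2^{\lfloor\sqrt{d}/10\rfloor}$ steps on some acyclic unique sink
orientation of the $d$-cube. The rule may use unlimited memory and
computation, and it may switch several improving coordinates at once.
The best lower bound in the literature that covers all such rules is
almost quadratic. Up to the constant in the exponent, the new bound
equals the upper bound for the randomized \RF\ rule. We also show that
the result cannot extend to linear objective functions. For those, there
are deterministic rules of the same kind (not known to be efficiently
computable) that take $O(d^4)$ steps on combinatorial $d$-cubes, and
$m^{O(\log d)}$ steps on arbitrary simple $d$-polytopes with $m$ facets.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{simplex method}~\cite{Dantzig} minimizes a linear function
over a polytope by walking from vertex to vertex along improving edges.
As is customary, we assume that the polytope is simple and that no edge
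is level with respect to the objective function. Directing each edge
towards its better end then yields an acyclic graph in which every
nonempty face has exactly one sink. Any orientation with these two
properties is called an \emph{acyclic unique sink orientation} (AUSO),
whether or not it comes from a linear function. An AUSO of the $d$-cube
is also called an \emph{abstract cube}.

The length of the walk depends on the \emph{pivot rule} that selects the
edges. Since the work of Klee and Minty~\cite{KM}, the central question
has been whether some rule always finds a walk of polynomial length. We
call a rule \emph{orientation-based} if all it learns about the instance
is which vertices it has visited, and which edges are outgoing at these
vertices. In the language of linear programming, it sees the bases and
the signs of the reduced costs. It may remember all of this and process
it in any way. Examples are Bland's rule and the history-based rules of
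Zadeh, Cunningham, and Johnson (with ties broken on the basis of the same
information), as well as the randomized rules \RE\ and \RF. Rules that
compare numbers, such as Dantzig's rule or \GD, are not of this kind.

The subexponential bounds of Kalai~\cite{Kalai} and of Matou\v{s}ek,
Sharir and Welzl~\cite{MSW} do not depend on linearity. On abstract
$d$-cubes, \RF\ takes at most $e^{2\sqrt d}$ steps in
expectation~\cite{Gaertner}, and Hansen and Zwick~\cite{HZ26} have
recently found a randomized sink-finding algorithm that lowers the
constant in the exponent to $\sqrt2+o(1)$. For \RE, G\"artner and
Kaibel~\cite{GK} obtained the first nontrivial upper bounds, which were
improved to $O(1.8^d)$ for cubes in~\cite{HPZ}. Without randomization,
only exponential upper bounds are known for abstract cubes~\cite{SW}.

Lower bounds have mostly been proved one rule at a time. Abstract cubes
that force superpolynomially many steps are known for
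\RF~\cite{Matousek}, for \RE~\cite{MS,HZ16}, for the rule that switches
all improving coordinates simultaneously~\cite{SS05}, and for the three
history-based rules named above~\cite{AF,Thomas}. Several of these rules
are slow on actual linear programs as well (see, e.g.,~\cite{AF,FHZ}).
Disser, Loho, Maat and Mosis~\cite{DLMM} treat whole classes of rules on
linear programs; their rules have few memory states and use only certain
rankings of the improving edges. These results leave room for a
cleverer deterministic rule that is polynomial on all abstract cubes. To
our knowledge, the best published lower bound that applies to all
deterministic rules is the $\Omega(d^2/\log d)$ bound of Schurr and
Szab\'o~\cite{SS04}, which even holds for algorithms that may inspect
arbitrary vertices.

In this paper, we show that there is no such rule. Every deterministic
orientation-based rule needs $2^{\Omega(\sqrt d)}$ steps on some abstract
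$d$-cube (Theorem~\ref{thm:lower}). Thus no rule of this kind can improve
on the bound for \RF\ by more than a constant factor in the exponent. The
theorem also covers rules that switch an arbitrary nonempty set of
improving coordinates in one step, as in policy iteration and strategy
improvement. The proof is an adversary argument. As in~\cite{SS04,MS},
the rule is trapped in a face that can be reoriented at will. Each such
trap uses up some coordinates, and the new ingredient is a way of getting
these coordinates back.

In a second part, we show that linear objective functions behave
differently. There is a deterministic orientation-based pivot rule that
takes a quasi-polynomial number of steps on every linear program over a
simple polytope (Theorem~\ref{thm:general}), and one that takes $O(d^4)$
steps if the polytope is a combinatorial cube (Theorem~\ref{thm:cubes}).
These rules combine the halving algorithm from learning
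theory~\cite{Littlestone} with counting arguments as
in~\cite{Develin,FGKS} and, for general polytopes, with the recursion of
Kalai and Kleitman~\cite{KalaiHeight,KK}. We only bound their number of
pivots, and not the time needed to select a pivot. Gaps between abstract
and realizable orientations were previously shown within a special class
of cubes due to Matou\v{s}ek, for \RF~\cite{Gaertner} and for the number
of vertex queries~\cite{WW}.

\section{A Lower Bound for Abstract Cubes}
\label{sec:lower}

In this section, we work with the cube $\{0,1\}^d$, $d\ge1$, and we
identify faces with their vertex sets. For vertices $x,y$, let $x\sd y$
be the set of coordinates in which they differ, and let $x\oplus S$ be
the vertex obtained from $x$ by flipping the coordinates in $S$. The set
of coordinates that vary on a face $F$ is denoted by $\free(F)$.

An orientation of $F$ is described by its \emph{outmap} $s$, where
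$s(x)\subseteq\free(F)$ is the set of coordinates of the edges directed
away from $x$. By a lemma of Szab\'o and Welzl~\cite{SW}, a map
$s:F\to2^{\free(F)}$ is the outmap of an orientation with a unique sink
in every nonempty face if and only if
\begin{equation}
  \label{eq:SW}
  \text{some $i\in x\sd y$ lies in exactly one of $s(x)$ and $s(y)$}
\end{equation}
for all distinct $x,y\in F$. For every $o\in F$, the \emph{uniform}
orientation $x\mapsto x\sd o$ is an AUSO of $F$ with sink $o$.

\begin{definition}[Switching rule]
  A \emph{deterministic switching rule} assigns to every finite sequence
  $(v_1,S_1),\dots,(v_t,S_t)$ of vertices and nonempty sets of
  coordinates a nonempty set $T\subseteq S_t$. Its run on an AUSO $s$
  from a vertex $v_1$ is given by $S_t=s(v_t)$ and $v_{t+1}=v_t\oplus T$.
  The run ends when the sink is reached.
\end{definition}

The deterministic orientation-based pivot rules on the cube are the
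switching rules with $|T|=1$ throughout. (If a rule is only specified on
sequences that can actually occur, we extend it arbitrarily.)

Fix a rule and a start vertex. We let the rule play against an adversary.
In each \emph{step}, the adversary announces a nonempty set $S$ as the
outmap of the current vertex $v$, and the rule responds by moving to a
new current vertex. We have to keep this game going for a long time, in
such a way that in the end all announcements $(v,S)$ are true in one AUSO.

\subsection{Flexible Records}

A \emph{partial assignment} on a face $F$ is a map
$\beta:\dom\beta\to\{0,1\}$ with $\dom\beta\subseteq\free(F)$. We write
$|\beta|:=|\dom\beta|$, and we denote by $F[\beta]$ the face formed by
the vertices of $F$ that agree with $\beta$. Two partial assignments
\emph{clash} if they take different values at some common coordinate.
The restriction of a vertex $v$ to a set $S$ of coordinates is written
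$v|_S$.

Let $\cB$ be a finite family of partial assignments on $F$, which we
think of as \emph{obstacles}. A vertex $x\in F$ is \emph{visible} from
$o\in F$ if for every $\beta\in\cB$ there is a coordinate $i\in\dom\beta$
with
$$
x_i\ =\ o_i\ \ne\ \beta_i\ .
$$
Such a coordinate is called a \emph{witness} for $x$ and $\beta$. In
other words, the smallest face containing $x$ and $o$ misses all faces
$F[\beta]$. We denote the set of visible vertices by $\Vis_F(o,\cB)$.

\begin{definition}[Record, flexible]
  A \emph{record} on $F$ is a set $\tau$ of pairs $(v,S)$ with $v\in F$
  and $S\subseteq\free(F)$. An AUSO $s$ of $F$ \emph{realizes} $\tau$ if
  $s(v)=S$ for all $(v,S)\in\tau$. The pair $(\tau,\cB)$ is
  \emph{flexible} on $F$ if the following conditions hold.
  \begin{enumerate}
  \item For every $(v,S)\in\tau$, the vertex $v$ agrees with some
    $\beta\in\cB$.
  \item For every $o\in F$, some AUSO $s$ of $F$ realizes $\tau$ and
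    satisfies
    $$
    s(x)\ =\ x\sd o\qquad\text{for all }x\in\Vis_F(o,\cB)\ .
    $$
  \end{enumerate}
\end{definition}

The empty record with no obstacles is flexible on every face. If
$(\tau,\cB)$ is flexible, then every vertex outside the obstacles can
still become the sink.

We will modify orientations by means of the following variant of the
reorientation lemma of Schurr and Szab\'o~\cite{SS04}.

\begin{lemma}
  \label{lem:reorient}
  Let $s$ be an AUSO of $F$, let $D\subseteq\free(F)$, and let
  $Z\subseteq F$ be a set that no directed edge leaves. Suppose that
  flipping a coordinate from $D$ in a vertex $x\in Z$ always yields a
  vertex of $Z$ and does not change $s(x)\setminus D$.

  Let $s':F\to2^{\free(F)}$ coincide with $s$ outside $Z$ and satisfy
  $s'(x)\setminus D=s(x)\setminus D$ for $x\in Z$. If $s'$
  satisfies~\eqref{eq:SW} for all distinct $x,y\in Z$ and has no directed
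  cycle within $Z$, then $s'$ is an AUSO of $F$.
\end{lemma}

\begin{proof}
  Condition~\eqref{eq:SW} only needs to be checked for $x\in Z$ and
  $y\notin Z$. Let $x'$ agree with $y$ on $D$ and with $x$ elsewhere.
  Then $x'\in Z$, so $x'\ne y$, and some $i\in x'\sd y$ lies in exactly
  one of $s(x')$ and $s(y)$. We have $i\notin D$ and therefore
  $i\in x\sd y$. Because of $s(x')\setminus D=s'(x)\setminus D$, the
  coordinate $i$ lies in exactly one of $s'(x)$ and $s'(y)$.

  The edges between $Z$ and its complement have not changed, so they all
  point into $Z$. A directed cycle would thus lie within $Z$ or within
  its complement, and neither is possible.
\end{proof}

\begin{lemma}
  \label{lem:single}
  For $v\in F$ and $S\subseteq\free(F)$, the pair
  $\big(\{(v,S)\},\{v|_S\}\big)$ is flexible on $F$.
\end{lemma}

\begin{proof}
  Given $o\in F$, let $P:=S\cap(v\sd o)$ and $H:=F[v|_P]$. Define
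  $$
  s(x)\ :=\
  \begin{cases}
    x\sd(v\oplus S) & \text{if } x\in H,\\
    x\sd o & \text{if } x\in F\setminus H.
  \end{cases}
  $$
  Within $H$ and within $F\setminus H$, this is a restriction of a
  uniform orientation. For $x\in H$ and $y\notin H$, there is some
  $i\in P$ with $y_i=o_i\ne x_i$, and then $i\in s(x)\setminus s(y)$.
  Hence~\eqref{eq:SW} holds and no edge enters $H$, so $s$ is an AUSO.
  We have $s(v)=S$. Finally, a witness for a visible vertex $x$ is a
  coordinate $i\in P$ with $x_i\ne v_i$, so $x\notin H$.
\end{proof}

The next lemma is the key to reusing coordinates. For partial assignments
$\beta$ and $\kappa$, let $\beta/\kappa$ arise from $\beta$ by deleting
those coordinates $i\in\dom\beta\cap\dom\kappa$ for which
$\beta_i=\kappa_i$. We put $\cB/\kappa:=\{\beta/\kappa:\beta\in\cB\}$.

\begin{lemma}
  \label{lem:compose}
  Let $(\tau,\cB)$ be flexible on $F$, let $\kappa$ be a partial
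  assignment on $F$ that clashes with every member of $\cB$, and let
  $(\tau',\cB')$ be flexible on $F[\kappa]$. Then
  $$
  \big(\tau\cup\tau',\ (\cB/\kappa)\cup\cB'\big)
  $$
  is flexible on $F$.
\end{lemma}

\begin{proof}
  Put $F':=F[\kappa]$ and $\cB^*:=(\cB/\kappa)\cup\cB'$. Clearly, every
  vertex recorded in $\tau\cup\tau'$ agrees with a member of $\cB^*$.
  Now let $o\in F$ be given. Let $o'\in F'$ agree with $o$ outside
  $\dom\kappa$, and put $D:=o\sd o'\subseteq\dom\kappa$. We first build
  an AUSO that is suitable for $o'$, and then reverse some edges.

  Choose an AUSO $s_0$ of $F$ that realizes $\tau$ and equals $x\sd o'$
  on $\Vis_F(o',\cB)$. Since $\kappa$ clashes with all members of $\cB$,
  we have $F'\subseteq\Vis_F(o',\cB)$, and $F'$ contains no vertex
  recorded in $\tau$. In particular, $s_0(x)\subseteq\free(F')$ for all
  $x\in F'$. By Lemma~\ref{lem:reorient} (applied to the sets $F'$ and
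  $\free(F')$), we may replace the orientation of $F'$ by any AUSO of
  $F'$. We take one that realizes $\tau'$ and equals $x\sd o'$ on
  $\Vis_{F'}(o',\cB')$. The result is an AUSO $s_1$ of $F$ that realizes
  $\tau\cup\tau'$.

  Let $Z:=\Vis_F(o,\cB^*)$. We claim that no witness for a vertex
  $x\in Z$ and a member of $\cB^*$ lies in $D$. For the members of
  $\cB'$ this is clear, as their domains are disjoint from $\dom\kappa$.
  Suppose that $i\in D$ is a witness for $x$ and $\beta/\kappa$. Then
  both $\beta_i$ and $\kappa_i$ differ from $o_i$. Thus
  $\beta_i=\kappa_i$, and $i$ has been deleted in $\beta/\kappa$, a
  contradiction.

  The claim has three consequences. First, $Z$ is closed under flipping
  coordinates from $D$. Second, every witness $i$ for $x\in Z$ satisfies
  $x_i=o_i=o'_i$. Therefore $Z\subseteq\Vis_F(o',\cB)$ and
  $Z\cap F'\subseteq\Vis_{F'}(o',\cB')$, which gives
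  $$
  s_1(x)\ =\ x\sd o'\qquad\text{for all }x\in Z\ .
  $$
  Third, an outgoing edge at $x\in Z$ flips a coordinate with
  $x_i\ne o'_i$. This is not a witness, so the edge does not leave $Z$.

  By Lemma~\ref{lem:reorient}, we thus obtain an AUSO $s$ of $F$ by
  setting $s(x):=x\sd o$ for $x\in Z$ and $s(x):=s_1(x)$ otherwise. A
  recorded vertex agrees with a member of $\cB^*$ and hence does not lie
  in $Z$. So $s$ still realizes $\tau\cup\tau'$.
\end{proof}

Note that the coordinates in $\dom\kappa$ are incoming at all vertices
recorded in $\tau'$. Nevertheless, the lemma does not commit the sink to
$F[\kappa]$. The price is that each obstacle from $\cB$ loses up to
$|\kappa|$ coordinates.

\subsection{The Adversary}

We fix the parameters
$$
k\ :=\ \lfloor\sqrt d\rfloor\ ,\qquad g\ :=\ \frac{2d}{k}\ ,\qquad
\rho\ :=\ \exp(2k/g)\ .
$$
They satisfy $2k\le g$ and $\rho\le e$. The \emph{weight} of a partial
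assignment $\beta$ is
$$
w(\beta)\ :=\ \exp(-|\beta|/g)\ ,
$$
and the weight $w(\cB)$ of a family is the sum of the weights of its
members. Deleting at most $2k$ coordinates from $\beta$ increases its
weight by a factor of at most $\rho$.

\begin{definition}[Episode]
  Consider a (possibly empty) sequence of consecutive steps of the game
  that starts at a vertex of a face $F$, and in which only subsets of
  $\free(F)$ are announced. Let $\tau$ be the record of these
  announcements. The sequence is an \emph{episode} on $F$ with
  \emph{obstacles} $\cB$ and \emph{exit} $\kappa$ if
  \begin{enumerate}
  \item $(\tau,\cB)$ is flexible on $F$,
  \item $\kappa$ is a partial assignment on $F$ with $|\kappa|\le2k$ that
    clashes with every member of $\cB$, and
  \item the current vertex at the end of the sequence lies in
    $F[\kappa]$.
  \end{enumerate}
\end{definition}

After an episode, a new one can be played in $F[\kappa]$. Merely
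repeating this would soon exhaust the dimension. We therefore need to
replace two nested exits by a single one. This requires steering the rule
into a face of small codimension that avoids a given family of obstacles.
The following two lemmas hold regardless of what has happened earlier in
the game.

\begin{lemma}
  \label{lem:escape}
  Suppose that the current vertex lies in the face $F$. Let $\cA$ be a
  family of partial assignments on $F$ with $w(\cA)\le W$, where
  $0<W<1/\rho$. Then the adversary can play an episode on $F$ whose
  obstacles have weight at most $2\rho W$, and whose exit clashes with
  every member of $\cA$.
\end{lemma}

\begin{proof}
  The adversary builds the exit $\kappa$ one coordinate at a time,
  starting from the empty assignment and keeping the current vertex $v$
  in $F[\kappa]$. There are two kinds of moves.
  \begin{itemize}
  \item \emph{Hold} a coordinate $i\in\free(F[\kappa])$: extend $\kappa$
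    by $\kappa_i:=v_i$. No step of the game is played.
  \item \emph{Offer} a nonempty set $S\subseteq\free(F[\kappa])$:
    announce $(v,S)$ and create the obstacle $v|_S$. Then pick a
    coordinate $i\in S$ that the rule flips in response, and extend
    $\kappa$ by its new value $\kappa_i:=1-v_i$.
  \end{itemize}

  Any sequence of $t\le2k$ such moves is an episode, with the created
  obstacles and with exit $\kappa$. Conditions (2) and (3) are immediate.
  For (1), let $F=F_0\supset F_1\supset\dots\supset F_t$ be the
  successive faces $F[\kappa]$. By backward induction on $j$, the
  announcements and obstacles of the moves $j+1,\dots,t$ form a flexible
  pair on $F_j$. Indeed, we can apply Lemma~\ref{lem:compose} on $F_j$,
  with the one-coordinate assignment made in move $j+1$. The first pair
  is the empty one in case of a hold, and the one from
  Lemma~\ref{lem:single} in case of an offer. In the latter case $v|_S$
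  loses no coordinate, due to $\kappa_i\ne v_i$.

  Call $\alpha\in\cA$ \emph{alive} as long as it does not clash with
  $\kappa$. In a first stage, we use at most $k$ moves to reduce the
  number of alive members to at most $k$. Let $q$ be the largest integer
  with
  \begin{equation}
    \label{eq:q}
    W\exp\big((k+q)/g\big)\ \le\ k\ .
  \end{equation}
  Since $W\exp((k+1)/g)\le\rho W<1$, we have $q\ge1$. The maximality of
  $q$ yields
  \begin{equation}
    \label{eq:qweight}
    k\exp(-q/g)\ <\ W\exp\big((k+1)/g\big)\ \le\ \rho W\ .
  \end{equation}
  We use a potential in the manner of Erd\H{o}s and Selfridge~\cite{ES}.
  Put
  $$
  p(\alpha)\ :=\ \frac{\max\{0,|\alpha|-k-q\}}{2d}\ \le\ \frac12
  \qquad\text{and}\qquad
  \Phi_r\ :=\ \sum_{\alpha\text{ alive}}\big(1-p(\alpha)\big)^r\ .
  $$
  Initially, (\ref{eq:q}) gives
  \begin{equation}
    \label{eq:initial}
    \Phi_k\ \le\ \sum_{\alpha\in\cA}\exp\big(-kp(\alpha)\big)
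    \ \le\ \sum_{\alpha\in\cA}\exp\big(-(|\alpha|-k-q)/g\big)
    \ \le\ k\ .
  \end{equation}
  For $r=k,k-1,\dots,1$, we make at most one move, in such a way that
  $\Phi_{r-1}$ after the move is at most $\Phi_r$ before the move. To
  this end, give $\alpha$ the \emph{mass}
  $\mu(\alpha):=(1-p(\alpha))^{r-1}$, and let
  $$
  \Delta\ :=\ \sum_{\alpha\text{ alive}}\mu(\alpha)p(\alpha)
  \ =\ \Phi_{r-1}-\Phi_r\ .
  $$
  It suffices to kill alive members of total mass at least $\Delta$. If
  $\Delta=0$, no move is needed. Otherwise, let $\cA^+$ consist of the
  alive members with $p(\alpha)>0$, and let $M>0$ be their total mass.
  For $i\in\free(F[\kappa])$, consider the members $\alpha\in\cA^+$ with
  $i\in\dom\alpha$. Let $a_i$ be the mass of those with $\alpha_i=v_i$,
  and let $b_i$ be the mass of those with $\alpha_i\ne v_i$. As
  $|\kappa|\le k$, we have
  $$
  \sum_i(a_i+b_i)\ \ge\ \sum_{\alpha\in\cA^+}\mu(\alpha)(|\alpha|-k)
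  \ =\ qM+2d\Delta\ .
  $$
  If $b_i\ge\Delta$ for some $i$, we hold $i$, which kills mass at least
  $b_i$. If not, then $\sum_ia_i\ge qM+d\Delta$. In this case at least
  $q$ coordinates satisfy $a_i\ge\Delta$, for otherwise $a_i\le M$ would
  imply $\sum_ia_i\le(q-1)M+d\Delta$. We offer $q$ of these coordinates.
  Whichever $i$ among them is then added to $\kappa$, mass at least
  $a_i\ge\Delta$ is killed.

  At the end of the first stage, the number of alive members is $\Phi_0$,
  and this is at most $k$ by~(\ref{eq:initial}). The obstacles created so
  far have total weight at most $k\exp(-q/g)\le\rho W$,
  by~(\ref{eq:qweight}).

  In a second stage, we kill the remaining members one by one, using at
  most $k$ further moves. Let $\alpha$ be alive, and let
  $R:=\dom\alpha\setminus\dom\kappa$. From $w(\alpha)<1/\rho$ we get
  $|\alpha|>2k$, and so $|R|\ge|\alpha|-2k>0$. If $v_i\ne\alpha_i$ for
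  some $i\in R$, we hold $i$. Otherwise we offer $R$, which creates an
  obstacle of weight at most $\rho\,w(\alpha)$. In both cases, $\alpha$
  is killed. The obstacles of the second stage thus also have total
  weight at most $\rho W$.
\end{proof}

We now merge episodes in a binary pattern, similar to the one used
in~\cite{BS} for rebuilding data structures. Each doubling of the number
of steps only costs a constant factor in the weight.

\begin{lemma}
  \label{lem:double}
  Let $j\ge0$ be an integer, and suppose that the current vertex lies in
  a face $F$ of dimension $n\ge\max\{1,5jg\}$. Then the adversary can
  play an episode on $F$ that has at least $2^j$ steps, and whose
  obstacles have weight at most $\exp(5j-n/g)$.
\end{lemma}

\begin{proof}
  For $j=0$, a single offer of the set $\free(F)$, as in the previous
  proof, is such an episode.

  For the step from $j$ to $j+1$, let $n\ge5(j+1)g$, and put
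  $U:=\exp(5j-n/g)\le e^{-5}$. By induction, the adversary plays an
  episode with at least $2^j$ steps on $F$, with record $\tau_1$,
  obstacles $\cB_1$, and exit $\kappa_1$. The face $F_1:=F[\kappa_1]$ has
  dimension at least $n-2k\ge n-g\ge(5j+4)g$. So the adversary can
  continue with an episode with at least $2^j$ steps on $F_1$, with
  record $\tau_2$, obstacles $\cB_2$, and exit $\kappa_2$. The induction
  hypothesis gives
  $$
  w(\cB_1)\ \le\ U\qquad\text{and}\qquad w(\cB_2)\ \le\ \rho U\ .
  $$

  The current vertex now lies in $F_2:=F_1[\kappa_2]$. Let $\cA$ consist
  of the restrictions of all members of $\cB_1\cup\cB_2$ to $\free(F_2)$.
  A member of $\cB_1$ loses at most $4k$ coordinates, and a member of
  $\cB_2$ loses at most $2k$. Hence
  $$
  w(\cA)\ \le\ 2\rho^2U\ \le\ 2e^{-3}\ <\ 1/\rho\ .
  $$
  Using Lemma~\ref{lem:escape}, the adversary plays a third episode, on
  $F_2$, with record $\tau_3$, obstacles $\cB_3$ of weight at most
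  $4\rho^3U$, and an exit $\kappa$ that clashes with all members of $\cA$.

  We claim that the three episodes together form an episode on $F$ with
  obstacles
  $$
  \cB\ :=\ (\cB_1/\kappa_1)\cup(\cB_2/\kappa_2)\cup\cB_3
  $$
  and exit $\kappa$. By Lemma~\ref{lem:compose}, the pair
  $(\tau_2\cup\tau_3,(\cB_2/\kappa_2)\cup\cB_3)$ is flexible on $F_1$. A
  second application shows that $(\tau_1\cup\tau_2\cup\tau_3,\cB)$ is
  flexible on $F$. Every member of $\cB_1/\kappa_1$ or $\cB_2/\kappa_2$
  extends a member of $\cA$, so $\kappa$ clashes with all members of
  $\cB$. Moreover, $|\kappa|\le2k$, and the current vertex lies in
  $F_2[\kappa]\subseteq F[\kappa]$. This proves the claim. The combined
  episode has at least $2^{j+1}$ steps, and
  $$
  w(\cB)\ \le\ (\rho+\rho^2+4\rho^3)\,U\ \le\ 91\,U\ \le\ e^5U\ ,
  $$
  as required.
\end{proof}

Our main result follows.

\begin{theorem}
  \label{thm:lower}
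  For every deterministic switching rule on the $d$-cube (in particular,
  for every deterministic orientation-based pivot rule) and every start
  vertex, there is an AUSO of the $d$-cube on which the rule takes at
  least
  $$
  2^{\lfloor\sqrt d/10\rfloor}
  $$
  steps.
\end{theorem}

\begin{proof}
  Apply Lemma~\ref{lem:double} to the whole cube, with
  $$
  j\ :=\ \Big\lfloor\frac{d}{5g}\Big\rfloor
  \ =\ \Big\lfloor\frac{k}{10}\Big\rfloor
  \ =\ \Big\lfloor\frac{\sqrt d}{10}\Big\rfloor\ .
  $$
  By flexibility, the record of the resulting episode is realized by some
  AUSO. Since the rule is deterministic, its run on this AUSO repeats the
  game step by step. All announced outmaps are nonempty, so the run has
  at least $2^j$ steps.
\end{proof}

The theorem applies, for instance, to \RE\ and \RF\ when their random
choices are supplied by an arbitrary deterministic generator, even one
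that is fed with the whole history of the run.

\section{Upper Bounds for Linear Programs}
\label{sec:upper}

The adversary of Section~\ref{sec:lower} profits from the enormous number
of AUSOs. Linear functions induce far fewer orientations. A rule can
exploit this by keeping a list of all orientations that are still
possible, and by walking to a place where the list is bound to shrink.
The difficulty is that this place must be reached by a short
\emph{directed} path from the current vertex. We first treat general
polytopes, and then give a sharper argument for cubes.

\subsection{The General Approach}

Let $P$ be a simple $d$-polytope, $d\ge2$, whose facets are numbered
$1,\dots,m$, and let $\varphi$ be a linear function that is not constant
on any edge. We identify a vertex $v$ with the set of the $d$ facets
containing it. For each $i\in v$, exactly one edge at $v$ leaves the facet
$i$; it ends at the only other vertex that contains $v\setminus\{i\}$.
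Let $\out(v)\subseteq v$ be the set of those $i$ for which $\varphi$
decreases along this edge. The set of vertices together with the map
$\out$ is called the \emph{type} of $(P,\varphi)$.

An orientation-based pivot rule knows $d$ and $m$, but not the type. At
each vertex $v$ that it visits, it observes $v$ and $\out(v)$, and it
selects an element of $\out(v)$. The following estimate is standard
(compare~\cite{Develin,FGKS}).

\begin{lemma}
  \label{lem:count}
  For given $d$ and $m$, there are at most $2^{O(dm^2)}$ types.
\end{lemma}

\begin{proof}
  Write $P=\{x:Ax\le b\}$, with one row per facet, and
  $\varphi(x)=c^Tx$. A $d$-set $v$ is a vertex if and only if the
  submatrix $A_v$ is regular and $A_v^{-1}b_v$ strictly satisfies the
  other inequalities. In this case, $\out(v)$ is given by the signs of
  the entries of $c^TA_v^{-1}$. By Cramer's rule, the type is thus
  determined by the signs of the minors of the matrix
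  $\left(\begin{smallmatrix}A&b\\c^T&0\end{smallmatrix}\right)$. These
  are $N\le2^{m+d+2}$ polynomials of degree at most $d+1$ in
  $p=(m+1)(d+1)\le N$ variables. Now $N\ge p\ge2$ real polynomials of
  degree at most $\delta$ in $p$ variables have at most $(50\delta N/p)^p$
  sign patterns (see~\cite[Sect.~6.2]{MatousekBook}).
\end{proof}

We set
$$
L\ :=\ (2d)^{\lfloor\log_2m\rfloor+1}\qquad\text{and}\qquad
\eps\ :=\ \frac{1}{m(L+1)}\ .
$$
Consider a moment at which the rule has just observed $v$ and $\out(v)$.
Let $\cH$ be the set of all types that are consistent with the
observations made so far. We call them \emph{candidates}. The true type is
one of them.

\begin{definition}[Safe prediction]
  A \emph{prediction} is a quadruple $(u,i,u',S)$. It is \emph{true} in a
  type if $u$ is a vertex with $i\in\out(u)$, the edge at $u$ that leaves
  facet $i$ ends at $u'$, and $\out(u')=S$. It is \emph{safe} if it is
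  true in more than $(1-\eps)|\cH|$ candidates.
\end{definition}

By the union bound,
\begin{equation}
  \label{eq:union}
  \text{any $1/\eps$ safe predictions are simultaneously true in some
  candidate.}
\end{equation}
We regard a safe prediction $(u,i,u',S)$ as an arc from $u$ to $u'$ with
label $i$. Let $\Gamma$ be the part of the resulting directed graph that
is reachable from $v$. Put $\sigma(v):=\out(v)$, and $\sigma(u'):=S$ for
each arc $(u,i,u',S)$ of $\Gamma$. By~(\ref{eq:union}), applied to pairs
of predictions, $\sigma$ is well-defined, and the label of each arc
leaving $u$ belongs to $\sigma(u)$. We call a node $u$ of $\Gamma$
\emph{open} if some element of $\sigma(u)$ is not the label of an arc
leaving $u$.

The graph $\Gamma$ need not be part of the graph of any one candidate.
However, (\ref{eq:union}) provides enough consistency for the argument of
Kalai and Kleitman~\cite{KalaiHeight,KK}.

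\begin{lemma}
  \label{lem:path}
  Some path in $\Gamma$ of length at most $L$ leads from $v$ to a node
  $t$ that is open or satisfies $\sigma(t)=\emptyset$.
\end{lemma}

\begin{proof}
  Assume that no node within distance $L$ from $v$ is open. For
  $0\le n\le d$ and $j\ge0$, define $f(n,j)$ by $f(0,j)=f(n,0)=0$ and
  $$
  f(n,j)\ =\ 2f(n,j-1)+f(n-1,j)+1\qquad(n,j\ge1)\ .
  $$
  Then $f(n,j)=\sum_{n'=1}^n(2f(n',j-1)+1)$ for $j\ge1$, and induction on
  $j$ gives $f(n,j)\le(2d)^j-1$.

  For a set $J$ of facets, a \emph{$J$-path} is a path in $\Gamma$
  (possibly of length zero) that starts at a node containing $J$ and has
  no label in $J$. All its nodes then contain $J$. It \emph{touches} the
  facets outside $J$ that belong to at least one of its nodes. We prove
  the following claim by induction on $n+j$.

  \smallskip
  \emph{Let $u$ have distance at most $L-f(n,j)$ from $v$, and let
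  $J\subseteq u$ with $|J|=d-n$. If the $J$-paths from $u$ of length at
  most $f(n,j)$ together touch fewer than $2^j$ facets, then one of them
  ends at a node $t$ with $\sigma(t)\subseteq J$.}
  \smallskip

  The lemma is the case $u=v$, $J=\emptyset$, $n=d$, and
  $j=\lfloor\log_2m\rfloor+1$.

  For $n=0$, we have $\sigma(u)\subseteq u=J$. For $n\ge1$ and $j=0$, the
  hypothesis cannot hold. So let $n,j\ge1$, and put $a:=f(n,j-1)$ and
  $b:=f(n-1,j)$. Let $T$ be the set of facets touched by $J$-paths from
  $u$ of length at most $a$. If $|T|<2^{j-1}$, we are done by induction.
  Hence we assume $|T|\ge2^{j-1}$.

  For each $i\in T$, follow a $J$-path of length at most $a$ to a node
  containing $i$, and apply the induction hypothesis there, with
  $J\cup\{i\}$, $n-1$, and $j$. This yields a $J$-path of length at most
  $a+b$ from $u$ to a node $t_i$ with
  $$
  \sigma(t_i)\ \subseteq\ J\cup\{i\}\ \subseteq\ t_i\ .
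  $$
  If $i\notin\sigma(t_i)$ for some $i\in T$, we are done. Otherwise, as
  $t_i$ is not open, there is an arc with label $i$ from $t_i$ to some
  node $t_i'$.

  Suppose that for some $i\in T$, no $J$-path from $t_i'$ of length at
  most $a$ touches a facet in $T$. Then these paths together touch fewer
  than $2^j-|T|\le2^{j-1}$ facets. By induction, one of them ends at a
  node $t$ with $\sigma(t)\subseteq J$. The resulting path from $u$ to
  $t$ has length at most $2a+b+1=f(n,j)$, as required.

  It remains to exclude that for every $i\in T$, some path of length
  between $1$ and $a+1$ leads from $t_i$ to a node
  $y_i\supseteq J\cup\{\pi(i)\}$ with $\pi(i)\in T$. Consider the arcs of
  these paths, together with one arc entering each $t_i\ne v$. These are
  at most $m(a+2)\le1/\eps$ safe predictions, so they are all true in the
  type of some pair $(P',\varphi')$ that is a candidate. In this type,
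  $\out(t_i)\subseteq J\cup\{i\}$, which means that $t_i$ minimizes
  $\varphi'$ on the intersection of the facets in $J\cup\{i\}$. It
  follows that
  $$
  \varphi'(t_{\pi(i)})\ \le\ \varphi'(y_i)\ <\ \varphi'(t_i)
  \qquad\text{for all }i\in T\ .
  $$
  This fails for an index $i$ with smallest $\varphi'(t_i)$.
\end{proof}

\begin{theorem}
  \label{thm:general}
  There is a deterministic orientation-based pivot rule that, on every
  simple $d$-polytope with $m$ facets, for every linear objective
  function that is not constant on any edge, and from every start vertex,
  reaches the optimum within
  $$
  O\big(d^3\,m^{2\log_2d+5}\big)
  $$
  steps.
\end{theorem}

\begin{proof}
  The rule works in phases. At the beginning of a phase, it determines
  $\cH$ and the lexicographically first path as in Lemma~\ref{lem:path}.
  It pivots according to the labels of this path for as long as the
  predictions come true.

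  If a prediction fails, the phase ends, and fewer than
  $\eps|\cH|\le(1-\eps)|\cH|$ candidates remain. Otherwise, the rule
  arrives at the last node $t$. If $\sigma(t)=\emptyset$, this is the
  optimum. If $t$ is open, the rule ends the phase by one more pivot,
  using an element of $\sigma(t)$ that is not the label of an arc leaving
  $t$. The observed outcome is a prediction that was not safe, so again
  at most $(1-\eps)|\cH|$ candidates remain.

  The true type is never discarded. By Lemma~\ref{lem:count}, there are
  thus $O(dm^2/\eps)$ phases, each with at most $L+1$ steps. This makes
  $O(dm^3L^2)$ steps in total, and $L\le2d\,m^{1+\log_2d}$.
\end{proof}

\subsection{Specialization to Cubes}

For cubes, a simple majority vote suffices, and the paths become short.
We return to the notation of Section~\ref{sec:lower}. Let $\cH$ be a
nonempty set of AUSOs of $\{0,1\}^d$. We call a vertex $x$
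\emph{settled} if more than half of the members of $\cH$ have the same
outmap at $x$, and we denote this outmap by $\sigma(x)$. A path
$x_0,\dots,x_r$ is \emph{predicted} if for every $t<r$, the vertex $x_t$
is settled and $x_{t+1}=x_t\oplus\{i\}$ for some $i\in\sigma(x_t)$.

\begin{lemma}
  \label{lem:cubepath}
  For every face $F$ and every $v\in F$, some predicted path within $F$
  of length at most $\dim F$ leads from $v$ to a vertex $t$ that is not
  settled or satisfies $\sigma(t)\cap\free(F)=\emptyset$.
\end{lemma}

\begin{proof}
  We use induction on $\dim F$. If the path of length zero does not
  qualify, then $v$ is settled and there is some
  $i\in\sigma(v)\cap\free(F)$. The coordinate $i$ splits $F$ into two
  facets $F_0\ni v$ and $F_1\ni v\oplus\{i\}$. Apply the induction
  hypothesis to $v$ in $F_0$ and to $v\oplus\{i\}$ in $F_1$. This yields
  predicted paths of length at most $\dim F$ from $v$ to vertices
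  $t_0\in F_0$ and $t_1\in F_1$. If one of these is not settled, we are
  done. Otherwise, since two majorities intersect, some $s\in\cH$ agrees
  with $\sigma$ at both $t_0$ and $t_1$. With respect to $s$, these
  vertices are the sinks of $F_0$ and $F_1$, so one of them is the sink
  of $F$.
\end{proof}

\begin{theorem}
  \label{thm:cubes}
  For every nonempty set $\cH_0$ of AUSOs of the $d$-cube, there is a
  deterministic orientation-based pivot rule that takes at most
  $d\,(1+\log_2|\cH_0|)$ steps on each member of $\cH_0$, from each start
  vertex. In particular, there is such a rule that takes
  $$
  O(d^4)
  $$
  steps on all orientations induced by linear functions on combinatorial
  $d$-cubes.
\end{theorem}

\begin{proof}
  At the beginning of a phase, let $\cH$ consist of the members of
  $\cH_0$ that are consistent with all observations. The rule follows a
  path as in Lemma~\ref{lem:cubepath}, for the whole cube, until it
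  observes an outmap different from $\sigma$ or reaches the end of the
  path. Unless it has found the sink, at most half of the members of
  $\cH$ remain consistent. There are thus at most $1+\log_2|\cH_0|$
  phases, each with at most $d$ steps. The second statement follows from
  Lemma~\ref{lem:count} with $m=2d$.
\end{proof}

Consequently, a family of abstract cubes that witnesses
Theorem~\ref{thm:lower} for all rules must have $2^{2^{\Omega(\sqrt d)}}$
members. It cannot consist of instances with descriptions of polynomial
size.

\section{Conclusion}

Acyclicity and the unique sink property do not suffice for a polynomial
deterministic orientation-based pivot rule, however much memory and
computation the rule is given. On cubes, linearity does suffice, as far
as the number of pivots is concerned. Our rules for the linear case
search through exponentially many types, so they do not give faster
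algorithms for linear programming. They do show that a lower bound like
Theorem~\ref{thm:lower} on actual linear programs has to restrict the
rule further, for example in its memory or its running time.

Two questions remain. First, the best deterministic rule on abstract
cubes needs between $2^{\Omega(\sqrt d)}$ and $2^{O(d)}$ steps, and any
lower bound of the form $2^{\omega(\sqrt d)}$ would separate all
deterministic rules from \RF. Second, our adversary reacts to the choices
of the rule, and it relies on the rule being unable to leave a face whose
boundary edges all point inward. The proof therefore covers neither
randomized rules nor algorithms that inspect arbitrary vertices, and we do
not know whether a bound of the form $2^{d^{\Omega(1)}}$ holds for them.

\end{document}
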